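\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\adj}{adj}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jap}[1]{\langle#1\rangle}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fr}{\mathrm{fr}}
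\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{proposition}[theorem]{\bf Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\bf Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{\bf Remark}

\begin{document}

\title[Square-integrable complex potentials]{Schr\"odinger operators on the half-line with square-integrable complex potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pushnitski and \v Stampach attached a \emph{spectral pair} $(\nu,\psi)$ to a half-line Schr\"odinger operator with a complex potential $q$, and expressed it through Jost solutions when $q\in L^1$. We extend their formula for $\psi$ to all potentials that tend to zero in the mean, and their formula for the density of $\nu$ to a class containing $L^p$ for $1\le p\le2$. The exponent $2$ is optimal. For the Dirichlet boundary condition, we determine exactly which pairs arise from complex $q\in L^2$, which extends the Killip--Simon theorem to complex potentials. The description rests on an exact sum rule involving the entropy of $\nu$ and a weighted spherical area of the meromorphic continuation of $\psi$.
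\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The self-adjoint case}
We first recall the results for real potentials that serve as our model. Let $\bbR_+=(0,\infty)$ and let
\begin{equation}
Hf=-f''+qf,\qquad f'(0)+\alpha f(0)=0,
\label{eq:H}
\end{equation}
in $L^2(\bbR_+)$, where $\alpha=\infty$ stands for $f(0)=0$. If $q$ and $\alpha$ are real, $H$ has a spectral measure $\sigma$. For $q\in L^1$, the density of $\sigma$ at $\lambda=k^2>0$ is $k/\pi$ divided by the squared modulus of the Jost function.

The borderline class for this picture is $L^2$. Deift and Killip \cite{DK} proved that for $q\in L^2$ the density is still positive a.e.\ on $\bbR_+$. On the other hand, there are potentials lying in every $L^p$, $p>2$, for which $\sigma$ is singular \cite{KLS}. For $\alpha=\infty$, Killip and Simon \cite{KS2} found necessary and sufficient conditions for a measure to be the spectral measure of a real $q\in L^2$.

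\subsection{Integrable complex potentials}
For complex $q$ and $\alpha$, Pushnitski and \v Stampach \cite{PS2} replaced $\sigma$ by the \emph{spectral pair} $(\nu,\psi)$, consisting of an even measure $\nu$ and an odd function $\psi$ with $\abs\psi\le1$. For bounded $q$ they proved that the pair determines $q$ and $\alpha$. In \cite{PS3} they treated $q\in L^1$. Their main theorem states that if $\lambda=k^2>0$ is not a point mass of $\nu$, then
\begin{align}
\psi(\lambda)&=\frac{\ell_\alpha^\perp(\be)}{\overline{\ell_\alpha^\perp(\be)}},
\label{eq:psi}\\
\frac{\dd\nu}{\dd\lambda}(\lambda)&=\frac{2k}{\pi}
\frac{\abs{\ell_\alpha^\perp(\be)}^2}{\abs{\det\{L_\alpha^\perp(\bF_{+\ii}),L_\alpha^\perp(\bF_{-1})\}}^2}.
\label{eq:nu}
\end{align}
Here $\be$, $\bF_{-1}$, $\bF_{+\ii}$ are Jost solutions and $\ell_\alpha^\perp$, $L_\alpha^\perp$ are boundary functionals, all defined below.

The image of the map $q\mapsto(\nu,\psi)$ is not described in \cite{PS2,PS3}. As noted in \cite[Sec.~2.1]{PS2}, surjectivity results were available only for Jacobi matrices, see \cite{PS1,ELY}.

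\subsection{Square-integrable complex potentials: overview}
\emph{Our aim is to prove \eqref{eq:psi} and \eqref{eq:nu} in the whole range of $L^p$ spaces in which they hold, and to describe all spectral pairs of complex $L^2$ potentials.}

Our first result, Theorem~\ref{thm:psi}, gives \eqref{eq:psi} with no assumption on the rate of decay of $q$. It also covers the singular continuous part of $\nu$.

Our second result, Theorem~\ref{thm:nu}, constructs modified Jost solutions and gives \eqref{eq:nu} for a class containing $L^1+L^2$. It implies the analogue of the Deift--Killip theorem for $\abs H=\sqrt{H^*H}$.

Our third and principal result, Theorem~\ref{thm:sum}, concerns $\alpha=\infty$. It says that $q\mapsto(\nu,\psi)$ is a bijection from complex $L^2(\bbR_+)$ onto an explicit set of pairs, and it computes $\int((\Re q)^2+2(\Im q)^2)$ from the pair.

The difficulty, already visible in \cite{PS3}, is that an oscillatory and an exponential mode coexist at each energy. We study the length of the exponentially decaying solution together with the determinant of the Weyl solution. The logarithm of the first is subharmonic in $\Re\lambda>0$, and the logarithm of the modulus of the second is harmonic in $\Im\lambda>0$. They are linked on the positive axis by the density of $\nu$, and on the imaginary axis by a symmetry. Green's formula turns these two relations into a sum rule with non-negative terms.

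Several tools come from earlier work. The combination of a step-by-step sum rule with semicontinuity is due to Killip and Simon \cite{KS1,KS2}. Lemma~\ref{lma:ric} is a form of the Hartman--Wintner method \cite{HW}. Trace inequalities localised in energy were used by Killip \cite{K}, and Jost solutions were obtained as boundary values by Damanik and Simon \cite{DS}. Solving an inverse problem by a Riccati flow controlled by a Plancherel identity is the layer stripping idea of \cite{SWG}. The uniqueness proof follows Bennewitz \cite{B}, cf.\ \cite{PS2}. The role of the continuation of $\psi$ resembles that of the reflection coefficient in the $SU(2)$ nonlinear Fourier transform \cite{Ts}.

\subsection{The structure of the paper}
Section~\ref{sec:2} sets up the framework and Section~\ref{sec:3} contains the statements. Theorems~\ref{thm:psi} and \ref{thm:nu} are proved in Sections~\ref{sec:4} and \ref{sec:5}. The proof of Theorem~\ref{thm:sum} occupies Sections~\ref{sec:6} and \ref{sec:7}.

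\subsection{Notation}
As in \cite{PS3}, $\{a,b\}$ is the matrix with columns $a,b\in\bbC^2$, and $e_\pm=(1,\pm1)^T$. We write $u=\Re q$, $v=\Im q$, $\lambda=k^2$ and $G^\sharp(z)=\overline{G(\overline z)}$ (entrywise for matrices). Planar Lebesgue measure is $\dd^2z$. We use the sectors
\[
\Pi=\{k:\abs{\arg k}<\pi/4\},\qquad S_0=\{k:0<\arg k<\pi/4\}.
\]
Vague convergence of measures is tested on compactly supported continuous functions.

\section{The hermitisation framework}\label{sec:2}

\subsection{The spectral pair}
All potentials on $\bbR_+$ are assumed to satisfy
\begin{equation}
\sup_{x\ge0}\int_x^{x+1}\abs{q(y)}\dd y<\infty.
\label{eq:unif}
\end{equation}
For $\alpha\in\bbC\cup\{\infty\}$, let $H=H(q,\alpha)$ be given by \eqref{eq:H} on its maximal domain. Then $H$ is closed and densely defined, and $H^*=H(\overline q,\overline\alpha)$. This follows from \cite{DG}; the derivation in \cite[App.~A]{PS3} uses only \eqref{eq:unif}. Thus
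\[
\bH=\begin{pmatrix}0&H\\H^*&0\end{pmatrix}=-\epsilon\frac{\dd^2}{\dd x^2}+Q,\qquad
\epsilon=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad
Q=\begin{pmatrix}0&q\\\overline q&0\end{pmatrix},
\]
is self-adjoint, with no boundary condition at infinity. Hence for non-real $\lambda$ the $L^2$ solutions of
\begin{equation}
-\epsilon F''+QF=\lambda F
\label{eq:ev}
\end{equation}
form a two-dimensional space. We call them \emph{Weyl solutions}. Put
\[
\ell_\alpha(f)=\frac{\overline\alpha f'(0)-f(0)}{\sqrt{1+\abs\alpha^2}},\qquad
\ell_\alpha^\perp(f)=\frac{f'(0)+\alpha f(0)}{\sqrt{1+\abs\alpha^2}},
\]
with $\ell_\infty(f)=f'(0)$ and $\ell_\infty^\perp(f)=f(0)$. Let $L_\alpha(F)=(\ell_{\overline\alpha}(F_1),\ell_\alpha(F_2))^T$, and define $L_\alpha^\perp$ likewise. The Wronskian $[F,G]=\jap{\epsilon F',G}-\jap{\epsilon F,G'}$ satisfies
\begin{equation}
[F,G](0)=\jap{\epsilon L_\alpha(F),L_\alpha^\perp(G)}-\jap{\epsilon L_\alpha^\perp(F),L_\alpha(G)}.
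\label{eq:wr}
\end{equation}
The $M$-function is defined by
\begin{equation}
L_\alpha(F)=M_\alpha(\lambda)\,\epsilon L_\alpha^\perp(F)\quad\text{for all Weyl solutions }F.
\label{eq:M}
\end{equation}
It is a matrix Herglotz function with $M_\alpha(\overline\lambda)=M_\alpha(\lambda)^*$. By the symmetries of $Q$ (see \cite[Theorem~1.2]{PS2} and \cite[App.~B]{PS3}), its representing measure is
\begin{equation}
\dd\Sigma=\begin{pmatrix}1&\psi\\\overline\psi&1\end{pmatrix}\dd\nu,
\label{eq:Sigma}
\end{equation}
with $\nu$ even, $\psi$ odd and $\abs\psi\le1$. This defines the \emph{spectral pair} $(\nu,\psi)$.

\subsection{The real form of the equation}
Let
\[
U=\frac1{\sqrt2}\begin{pmatrix}1&-\ii\\1&\ii\end{pmatrix},\quad
J=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
\Omega=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad
V=\begin{pmatrix}u&-v\\v&u\end{pmatrix}.
\]
The substitution $F=Uf$ turns \eqref{eq:ev} into
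\begin{equation}
f''=(V-\lambda J)f=(V+K^2)f,\qquad K=\diag(-\ii k,k).
\label{eq:f}
\end{equation}
Any matrix solution $E$ satisfies
\begin{equation}
\frac{\dd}{\dd x}\Im(E^*JE')=-(\Im\lambda)E^*E.
\label{eq:flux}
\end{equation}
Now let $E(x,\lambda)$ be the matrix Weyl solution with $E(0)=I$. It is invertible, since the Dirichlet problem on $(x,\infty)$ is self-adjoint. We set
\begin{equation}
W_x=E'(x)E(x)^{-1},\qquad \cM_x=JW_x.
\label{eq:W}
\end{equation}
Each $\cM_x$ is a Herglotz function. Since $\cM_0=U^*\epsilon M_\infty\epsilon U$, the measure of $\cM_0$ is
\begin{equation}
\dd\widetilde\Sigma=\begin{pmatrix}1+\Re\psi&\Im\psi\\\Im\psi&1-\Re\psi\end{pmatrix}\dd\nu,
\label{eq:Sigmat}
\end{equation}
where $(\nu,\psi)$ is the Dirichlet pair. The matrices $V$ and $J$ are real, and $\Omega$ commutes with $V$ and anticommutes with $J$. Therefore
\begin{equation}
\cM_x^T=\cM_x,\qquad E(x,-\overline\lambda)=\Omega\,\overline{E(x,\lambda)}\,\Omega^{-1}.
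\label{eq:sym}
\end{equation}
For $q=0$, $\alpha=\infty$ and $k$ in the first quadrant, these objects are
\[
\cM_\fr=-JK=\diag(\ii k,k),\qquad \dd\nu_\fr=\frac{\sqrt{\abs\lambda}}{2\pi}\dd\lambda,\qquad\psi_\fr=\operatorname{sign}\lambda.
\]

\begin{lemma}\label{lma:cont}
If $q_n\to q$ weakly in $L^1(0,t)$ for every $t$, then the corresponding $\cM_x(\lambda)$ converge for all $x\ge0$ and $\Im\lambda>0$. In particular, the Dirichlet measures $\Sigma$ converge vaguely.
\end{lemma}
\begin{proof}
By Gronwall's inequality and the Arzel\`a--Ascoli theorem, solutions with convergent Cauchy data converge locally uniformly together with their derivatives. By \eqref{eq:flux}, a Weyl solution with Cauchy data of length one has $\norm f_{L^2}^2\le1/\Im\lambda$. By Fatou's lemma, every limit point of the planes of Cauchy data of Weyl solutions for $q_n$ is the corresponding plane for $q$. These planes are the graphs of $W_x$.
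\end{proof}

\section{Main results}\label{sec:3}

\subsection{The formula for $\psi$}
\begin{theorem}\label{thm:psi}
Let $\alpha\in\bbC\cup\{\infty\}$ and suppose that $\int_x^{x+1}\abs q\to0$ as $x\to\infty$. For each $k>0$ the equation
\[
-\be''+q\be=-k^2\overline\be
\]
has a solution, unique up to a non-zero real factor, such that $\be'/\be\to-k$ and $\overline\be/\be\to1$ as $x\to\infty$. The set
\[
Z_\alpha=\{k^2:k>0,\ \ell_\alpha^\perp(\be(\cdot,k))=0\}
\]
consists of eigenvalues of $\bH$ and has no accumulation points in $\bbR_+$. Formula \eqref{eq:psi} holds for $\nu$-a.e.\ $\lambda\in\bbR_+\setminus Z_\alpha$.
\end{theorem}

For the values of the pair at simple eigenvalues in $Z_\alpha$, see \cite[Theorem~1.13]{PS2} and \cite{PS3}; no decay of $q$ is involved there.

\subsection{The Jost solutions and the formula for $\nu$}
Put
\[
\norm q_x^2=\sum_{n\ge0}\Bigl(\int_{x+n}^{x+n+1}\abs q\Bigr)^2,\qquad
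\phi(x,k)=kx+\frac1{2k}\int_0^xu(y)\dd y.
\]
We write $q\in\ell^2(L^1)$ if $\norm q_0<\infty$. This class contains $L^1+L^2$.

\begin{theorem}\label{thm:nu}
Let $q\in\ell^2(L^1)$ and $\alpha\in\bbC\cup\{\infty\}$.
\begin{enumerate}[\rm(i)]
\item For $k\in\Pi$, equation \eqref{eq:ev} has a unique solution $\bF_{-1}$ such that
\[
\ee^{\phi(x,k)}\bF_{-1}\to e_-,\qquad\ee^{\phi(x,k)}\bF_{-1}'\to-ke_-,\qquad x\to\infty.
\]
It is analytic in $k$. For $k>0$ it equals $(\overline\be,-\be)^T$, with $\be$ suitably normalised.
\item For a.e.\ $k>0$ there is a solution $\bF_{+\ii}$, measurable in $k$, such that
\[
\ee^{\phi(x,-\ii k)}\bF_{+\ii}\to e_+,\qquad\ee^{\phi(x,-\ii k)}\bF_{+\ii}'\to\ii ke_+,\qquad x\to\infty,
\]
in measure on compact subsets of $\{k>0\}$. For a.e.\ $k$ it is unique up to adding a multiple of $\bF_{-1}$.
\item For a.e.\ $k>0$ the determinant in \eqref{eq:nu} is non-zero and \eqref{eq:nu} holds. In particular, $\dd\nu/\dd\lambda>0$ a.e.\ on $\bbR$.
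\end{enumerate}
\end{theorem}

\begin{remark*}$\,$
\begin{enumerate}[1.]
\item For $q\in L^1$ these solutions differ from those of \cite{PS3} by constant factors, which cancel in \eqref{eq:psi} and \eqref{eq:nu}.
\item Part (iii) fails in $L^p$ for every $p>2$. Indeed, for real $q$ and $\alpha$ the measure $\nu$ is the even part of $\sigma$ \cite[Theorem~1.7]{PS2}, so the examples of \cite{KLS} have $\dd\nu/\dd\lambda=0$ a.e.
\item We do not claim a.e.\ convergence in (ii). For Dirac systems with $L^2$ coefficients it can fail \cite{Den}.
\end{enumerate}
\end{remark*}

\subsection{The sum rule and the image of the spectral map}
By a \emph{pair} we mean any locally finite even measure $\nu\ge0$ on $\bbR$ together with an odd $\psi\in L^\infty(\nu)$, $\abs\psi\le1$. Write $\dd\nu=\omega\,\dd\nu_\fr+\dd\nu_{\rm s}$ with $\nu_{\rm s}$ singular, and define the \emph{entropy}
\[
\cS(\nu)=\int_0^\infty(\omega-1-\log\omega)\,\dd\nu_\fr+\frac12\nu_{\rm s}(\bbR)\in[0,\infty].
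\]
For $\Re\lambda>0$ let
\[
h(\lambda)=\tfrac23\bigl(\Re\lambda^{3/2}+\abs{\Im\lambda^{3/2}}\bigr).
\]
This weight is positive and comparable to $\abs\lambda^{1/2}\Re\lambda$. The spherical derivative of a meromorphic function $\Psi$ is denoted by $\mathsf s_\Psi=\abs{\Psi'}/(1+\abs\Psi^2)$.

\begin{definition}
A pair $(\nu,\psi)$ is \emph{admissible} if the following conditions hold.
\begin{enumerate}[\rm(a)]
\item $\cS(\nu)<\infty$.
\item There is a function $\Psi$, meromorphic in $\Re\lambda>0$, with $\abs\Psi=1$ on $\bbR_+$ and $\Psi(\lambda)\to1$ as $\lambda\to+\infty$, such that $\psi=\Psi$ holds $\nu$-a.e.\ on $\bbR_+\setminus Z$. Here $Z$ is the set of point masses $\lambda>0$ of $\nu$ with $\psi(\lambda)\ne\Psi(\lambda)$.
\item The quantity
\[
\cE(\nu,\psi)=\frac23\sum_{\lambda\in Z}\lambda^{3/2}+\frac1\pi\int_{\Re\lambda>0}h(\lambda)\,\mathsf s_\Psi(\lambda)^2\,\dd^2\lambda
\]
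is finite.
\end{enumerate}
\end{definition}
By (a), $\omega>0$ a.e., so $\Psi$ and $Z$ are determined by the pair.

\begin{theorem}\label{thm:sum}
Let $\alpha=\infty$.
\begin{enumerate}[\rm(i)]
\item The map $q\mapsto(\nu,\psi)$ is a bijection from $L^2(\bbR_+;\bbC)$ onto the set of admissible pairs.
\item For every $q\in L^2(\bbR_+;\bbC)$,
\begin{equation}
\frac18\int_0^\infty\bigl((\Re q)^2+2(\Im q)^2\bigr)\dd x=\cS(\nu)+\cE(\nu,\psi).
\label{eq:sum}
\end{equation}
\item If $\sup_x\int_x^{x+1}\abs q^2<\infty$ and the spectral pair of $q$ is admissible, then $q\in L^2$.
\end{enumerate}
\end{theorem}

We denote the two sides of \eqref{eq:sum} by $\cI(q)$ and $\cR(\nu,\psi)$.

\begin{remark*}$\,$
\begin{enumerate}[1.]
\item The data $\nu$ and $\Psi$ can be prescribed independently. For example, there are non-zero $q\in L^2$ with $\nu=\nu_\fr$. Also, any finite even singular measure occurs as $\nu_{\rm s}$.
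\item If $q$ is real, then $\Psi\equiv1$ and $-Z$ is the set of negative eigenvalues $\lambda_j$ of $H$. With $\dd\sigma_\fr=\pi^{-1}\sqrt\lambda\,\dd\lambda$ and $\omega=\dd\sigma/\dd\sigma_\fr$, \eqref{eq:sum} becomes
\[
\frac14\int_0^\infty q^2=\frac43\sum_j\abs{\lambda_j}^{3/2}+\int_0^\infty(\omega-1-\log\omega)\dd\sigma_\fr+\sigma_{\rm s}(\bbR).
\]
This is a half-line counterpart of the sum rule of \cite{KS2}, which is written in terms of the eigenvalues and the transmission coefficient of a whole-line operator.
\item We do not obtain a sum rule for $\alpha\ne\infty$.
\end{enumerate}
\end{remark*}

\section{Construction of the exponential Jost solution}\label{sec:4}

\subsection{A Riccati equation}
Write $f=A+B$ and $f'=K(B-A)$. Then \eqref{eq:f} becomes
\begin{equation}
A'=-KA-\tfrac12K^{-1}V(A+B),\qquad B'=KB+\tfrac12K^{-1}V(A+B).
\label{eq:AB}
\end{equation}
We write $A^f$, $B^f$ when the solution has to be indicated. For $Y=(A_1,A_2,B_1,B_2)^T$ the system reads $Y'=(\Lambda+\cV)Y$, where
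\[
\Lambda=\diag(\ii k,-k,-\ii k,k),\qquad\norm{\cV(x)}=p(x):=\abs{q(x)}/\abs k.
\]
Split the coordinates into two groups $Y_1,Y_2$, and split $\Lambda$ and $\cV$ into blocks accordingly. The subspaces $Y_2=z(x)Y_1$ are invariant under the system if and only if
\begin{equation}
z'=\Lambda_2z-z\Lambda_1+N(x,z),\qquad N(x,z)=\begin{pmatrix}-z&I\end{pmatrix}\cV(x)\begin{pmatrix}I\\z\end{pmatrix}.
\label{eq:ric}
\end{equation}
On such subspaces,
\begin{equation}
Y_1'=(\Lambda_1+\cV_{11}+\cV_{12}z)Y_1.
\label{eq:Y1}
\end{equation}

\begin{lemma}\label{lma:ric}
Suppose that the real parts of the diagonal entries of $\Lambda_2$ exceed those of $\Lambda_1$ by at least $\delta>0$, and that
\[
p_\delta(x):=\int_x^\infty\ee^{-\delta(y-x)}p(y)\dd y\le\frac14,\qquad x\ge x_0.
\]
Then \eqref{eq:ric} has a unique solution with $\norm z\le1$ on $[x_0,\infty)$, and $\norm z\le2p_\delta$. As long as the hypotheses hold, $z$ depends analytically on $k$, and continuously on $q$ in the norm \eqref{eq:unif}.
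\end{lemma}
\begin{proof}
For bounded $z$, equation \eqref{eq:ric} is equivalent to
\[
z(x)=-\int_x^\infty\ee^{\Lambda_2(x-y)}N(y,z(y))\ee^{-\Lambda_1(x-y)}\dd y.
\]
On the unit ball, $N$ is bounded by $2p$ and has Lipschitz constant at most $2\sqrt2\,p$. So the right-hand side is a uniform contraction of the unit ball of $L^\infty(x_0,\infty)$.
\end{proof}

We will also use the following consequence of Young's inequality for sequences:
\begin{equation}
\int_x^\infty\abs{q(y)}\int_y^\infty\ee^{-\delta(s-y)}\abs{q(s)}\dd s\,\dd y\le C(1+\delta^{-1})\norm q_x^2.
\label{eq:young}
\end{equation}

\subsection{Proof of Theorem~\ref{thm:psi}}
For $k$ in a compact subset of $\Pi$, Lemma~\ref{lma:ric} applies with $Y_1=A_2$ and $x_0$ large, and $p_\delta(x)\to0$. We obtain a solution $g(x,k)$ of \eqref{eq:f} with
\begin{equation}
Y^g=A_2^g\cdot\bigl((0,1,0,0)^T+o(1)\bigr),\qquad x\to\infty.
\label{eq:g}
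\end{equation}
It is unique up to a factor, and it decays exponentially by \eqref{eq:Y1}. If we normalise it by $A_2^g(x_0)=1$, it is analytic in $k$. For real $k$, \eqref{eq:g} means that $g_1/g_2\to0$, $g_1'/g_2\to0$ and $g_2'/g_2\to-k$. By uniqueness, $g$ is then real. Put
\begin{equation}
\bF_{-1}=\ii\sqrt2\,Ug,\qquad\be=g_2-\ii g_1.
\label{eq:eg}
\end{equation}
For real $k$ we have $\bF_{-1}=(\overline\be,-\be)^T$. The second formula in \eqref{eq:eg} identifies real solutions of \eqref{eq:f} with solutions of the anti-linear equation, and \eqref{eq:g} with the stated asymptotics. This proves the existence and uniqueness of $\be$.

The vector $\xi(\lambda)=\epsilon L_\alpha^\perp(\bF_{-1})$ is analytic near any given compact interval $\Delta\subset\bbR_+$. Its zeros are eigenvalues of $\bH$, so they are real and isolated. On $\Delta$ we have $\xi=(-\ell_\alpha^\perp(\be),\overline{\ell_\alpha^\perp(\be)})^T$, which gives the claims about $Z_\alpha$.

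By \eqref{eq:M}, $M_\alpha\xi=L_\alpha(\bF_{-1})$ is analytic across $\Delta$. By the integral representation of $M_\alpha$, this function differs from
\[
\int_\Delta\frac{\dd\Sigma(s)\xi(s)}{s-\lambda}
\]
by a function analytic across the interior of $\Delta$. Stieltjes inversion gives $\dd\Sigma\,\xi=0$ there. By \eqref{eq:Sigma}, the first component of this identity is \eqref{eq:psi}. \qed

\subsection{Proof of Theorem~\ref{thm:nu}(i)}\label{sec:4.3}
For $Y_1=A_2$ we have $\Lambda_1+\cV_{11}=-\phi'(x,k)$, and $\cV_{12}z$ is integrable by \eqref{eq:young}. So we can, and from now on do, normalise $g$ by
\begin{equation}
A_2^g(x)=\ee^{-\phi(x,k)}d_x,\qquad\log d_x=-\int_x^\infty\cV_{12}z\,\dd y=O(\norm q_x^2),\qquad x\ge x_0.
\label{eq:d}
\end{equation}
This normalisation does not depend on $x_0$. Hence $g$ is analytic in all of $\Pi$ and real for $k>0$, and (i) follows from \eqref{eq:g} and \eqref{eq:eg}. \qed

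If $q_n\to q$ in $\ell^2(L^1)$, the tails of the integrals in \eqref{eq:d} are uniformly small. Thus, by Lemma~\ref{lma:ric}, $\log d_x$ and $g(x,k)$ converge locally uniformly in $k$.

\section{The oscillatory Jost solution and the density of $\nu$}\label{sec:5}

Here we prove parts (ii) and (iii) of Theorem~\ref{thm:nu}, which are local in $k$. Fix $k_0>0$. Let $\cD$ be the open upper half-disc with centre $k_0$ and radius $k_0/4$, and let $[k_-,k_+]$ be its diameter. Choose $x_0$ so that \eqref{eq:d} holds for $k\in\overline\cD$. All constants below are uniform in $x\ge x_0$ and $k\in\cD$, and they also serve for the truncations $q_n=q\chi_{[0,n]}$.

\subsection{Estimates off the real axis}
Let $k\in\cD$. A Weyl solution $f$ satisfies
\begin{equation}
(\cM_\fr+\cM_x)f(x)=2\cM_\fr A(x).
\label{eq:MA}
\end{equation}
Since $\Im(\cM_\fr+\cM_x)>0$, it follows that $B(x)=R_xA(x)$ with
\[
R_x=2(\cM_\fr+\cM_x)^{-1}\cM_\fr-I.
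\]
The function $-(\cM_\fr+\cM_x)^{-1}$ is Herglotz, so $R_x$ has non-tangential limits a.e.\ on $[k_-,k_+]$. From \eqref{eq:MA} and \eqref{eq:flux} we get
\[
\Re k\,\abs{f_1(x)}^2+\Im k\,\abs{f_2(x)}^2+\Im\lambda\int_x^\infty\abs f^2=2\Im\jap{\cM_\fr A(x),f(x)}.
\]
Taking $A(x)=(1,0)^T$, we see that $\rho_x:=(R_x)_{11}=f_1(x)-1$ is bounded in $\cD$. For any unit vector $A(x)$, the same identity bounds $\abs{f(x)}$ and then $\norm f_{L^2(x,\infty)}$ by $C/\Im k$. By \eqref{eq:unif}, solutions obey the standard estimate $\abs{f(y)}+\abs{f'(y)}\le C\norm f_{L^2(y,y+1)}$. Hence $\abs f+\abs{f'}\le C/\Im k$ on $[x,\infty)$. Integrating the equation for $B$ in \eqref{eq:AB} from infinity gives
\begin{equation}
\norm{R_x}\le\frac C{\Im k}\int_x^\infty\ee^{-(y-x)\Im k}\abs{q(y)}\dd y.
\label{eq:R}
\end{equation}
Define
\[
\log a_x=\frac12\int_x^\infty\tr(K^{-1}VR_y)\dd y,\qquad\log b_x=\log a_x-\log d_x.
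\]
These functions are analytic in $\cD$. By \eqref{eq:young}, \eqref{eq:d} and \eqref{eq:R},
\begin{equation}
\abs{\log b_x}\le C(\Im k)^{-2}\norm q_x^2.
\label{eq:b}
\end{equation}

From now on, $f$ is the Weyl solution with $A(x_0)=\ee^{-\phi(x_0,-\ii k)}b_{x_0}(1,0)^T$. Liouville's formula for the first equation in \eqref{eq:AB} gives
\[
\det\{A^f(x),A^g(x)\}=\ee^{-\phi(x,k)-\phi(x,-\ii k)}a_x.
\]
Therefore the solution $f^{(x)}=f-\bigl(A_2^f(x)/A_2^g(x)\bigr)g$ has, at the point $x$,
\begin{equation}
A_1=\ee^{-\phi(x,-\ii k)}b_x,\qquad A_2=0,\qquad B_1=\rho_xA_1.
\label{eq:fx}
\end{equation}

\subsection{Boundary values}
\begin{lemma}\label{lma:bv}
The functions $b_x$ and $\rho_x$ have non-tangential limits a.e.\ on $[k_-,k_+]$. As $x\to\infty$, we have $b_x\to1$ and $\rho_x\to0$ in measure on $[k_-,k_+]$.
\end{lemma}
\begin{proof}
First let $q$ have compact support. Then $f$ equals $\ee^{-\phi(\cdot,-\ii k)}(1,0)^T$ near infinity, up to a multiple of $g$ that does not affect $f^{(x)}$. So $f^{(x)}$ is continuous in $k\in\overline\cD$. For real $k$, we evaluate the constant $\Im\jap{J(f^{(x)})',f^{(x)}}$ at infinity and, using \eqref{eq:fx}, at $x$. This gives $\abs{b_x}^2-\abs{b_x\rho_x}^2=1$. Hence $\log b_x$ is continuous in $\overline\cD$, and
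\begin{equation}
0\le\abs{\rho_x}^2\le2\log\abs{b_x}\quad\text{on }[k_-,k_+].
\label{eq:rho}
\end{equation}
Let $\varpi=(k-k_-)^2(k-k_+)^2$ and $G=\varpi\log b_x$. On the semicircle, $\abs\varpi=C(\Im k)^2$, so $\abs G\le C\norm q_x^2$ there by \eqref{eq:b}. On the diameter, $\Re G\ge0$. Cauchy's theorem and \eqref{eq:rho} now give
\[
\int_{\partial\cD}\abs{\Re G}\,\abs{\dd k}\le C\norm q_x^2,\qquad\int_{k_-}^{k_+}\varpi\abs{\rho_x}^2\dd k\le C\norm q_x^2.
\]
Fix a point of $\cD$. Its harmonic measure is bounded by a multiple of arc length, and the value of $G$ there is controlled by \eqref{eq:b}. Kolmogorov's theorem on conjugate functions therefore bounds the quasi-norm of $G$ in the Hardy space $H^{1/2}(\cD)$ by $C\norm q_x^2$.

For general $q$, use the truncations $q_n$. The corresponding $\log b_x$ and $\rho_x$ converge locally uniformly in $\cD$, by Lemma~\ref{lma:cont}, \eqref{eq:R} and Section~\ref{sec:4.3}. The $H^{1/2}$ bound is preserved in the limit. So is the bound for $\rho_x$, since the boundary values of these uniformly bounded analytic functions converge weakly. It remains to note that $\norm q_x\to0$.
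\end{proof}

\subsection{Proof of Theorem~\ref{thm:nu}(ii)}
The Cauchy data of $f$ at $x_0$ have non-tangential limits for a.e.\ $k\in[k_-,k_+]$. These limits define a solution, still denoted by $f$. For each $x$, \eqref{eq:fx} remains true for a.e.\ $k$. The bilinear Wronskian
\[
\cW(f,\tilde f)=f'^TJ\tilde f-f^TJ\tilde f'=2\bigl(A^T\cM_\fr\tilde B-B^T\cM_\fr\tilde A\bigr)
\]
is constant for solutions. It vanishes on Weyl solutions by \eqref{eq:sym}, so $\cW(f,g)=0$ also for real $k$.

There is a solution $\tilde g$, continuous in $k$, with $Y^{\tilde g}=B_2^{\tilde g}((0,0,0,1)^T+o(1))$. To construct it, repeat the proof of Lemma~\ref{lma:ric} with $Y_1=B_2$, integrating forwards from a large initial point. We have $\cW(g,\tilde g)=2kA_2^gB_2^{\tilde g}(1+o(1))\ne0$. So we can add to $f$ a multiple of $g$ to achieve $\cW(f,\tilde g)=0$; this does not change $f^{(x)}$.

The relations $\cW(f,g)=\cW(f,\tilde g)=0$ say that $B_2^f$ and $A_2^f$ are $o(\abs{Y^f})$. Together with \eqref{eq:fx}, this yields
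\[
\ee^{\phi(x,-\ii k)}Y^f(x)=b_x\bigl((1,0,\rho_x,0)^T+o(1)\bigr).
\]
By Lemma~\ref{lma:bv}, $\bF_{+\ii}=\sqrt2\,Uf$ has the required asymptotics.

For uniqueness, pass to a sequence $x_n\to\infty$ along which the convergence holds a.e. The difference of two such solutions then has zero Wronskian $\cW$ with each of the linearly independent solutions $f$, $\overline f$, $g$. Since $\cW$ is non-degenerate, the difference is a multiple of $g$. \qed

\subsection{Proof of Theorem~\ref{thm:nu}(iii)}
We can now argue as in \cite{PS3}. Evaluating Wronskians along $x_n$, we find that for a.e.\ $k$
\[
[\bF_{+\ii},\bF_{+\ii}]=4\ii k,\qquad[\bF_{+\ii},\bF_{-1}]=[\bF_{-1},\bF_{-1}]=0.
\]
Both solutions are linear combinations of limits of Weyl solutions, so they satisfy \eqref{eq:M} with $M_\alpha(\lambda+\ii0)$ for a.e.\ $k$. As they are linearly independent, it follows that $N=\epsilon\{L_\alpha^\perp(\bF_{+\ii}),L_\alpha^\perp(\bF_{-1})\}$ is invertible. By \eqref{eq:wr}, $N^*(\Im M_\alpha)N=\diag(2k,0)$. Thus
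\[
2\pi\frac{\dd\nu}{\dd\lambda}=\tr\Im M_\alpha(\lambda+\ii0)=\frac{2k\abs{L_\alpha^\perp(\bF_{-1})}^2}{\abs{\det N}^2}=\frac{4k\abs{\ell_\alpha^\perp(\be)}^2}{\abs{\det N}^2}.
\]
This is \eqref{eq:nu}. The numerator vanishes only on $Z_\alpha$. \qed

\section{The sum rule}\label{sec:6}

In the rest of the paper, $\alpha=\infty$.

\subsection{The large $\abs k$ expansions}
The matrix $X=W_x+K$, and the ratio $w=g_1/g_2$ for any solution with $g'=W_xg$, satisfy
\begin{align}
X'&=V+KX+XK-X^2,\label{eq:X}\\
w'&=\bigl((1+\ii)k+X_{11}-X_{22}\bigr)w+X_{12}-X_{21}w^2.\label{eq:w}
\end{align}
For smooth $q$ these equations have unique formal solutions in negative powers of $k$. Equating coefficients, we find
\begin{equation}
\begin{aligned}
X_{11}&=-\frac{\ii u}{2k}+\frac{u'}{4k^2}+\frac{\ii(u''-u^2)+2v^2}{8k^3}+O(k^{-4}),\\
X_{22}&=-\frac u{2k}-\frac{u'}{4k^2}+\frac{u^2-u''-2\ii v^2}{8k^3}+O(k^{-4}),\\
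X_{21}&=-\frac{(1+\ii)v}{2k}+O(k^{-2}),\qquad w=-\frac v{2k^2}+O(k^{-3}).
\end{aligned}
\label{eq:exp}
\end{equation}

\subsection{The step-by-step sum rule}
The next statement involves $q$ on a finite interval only, so that it can also be used in the inverse problem. Let $q\in C^\infty[0,t]$, and suppose that we are given solutions $E$ and $g$ of \eqref{eq:f} on $[0,t]$ with the following properties.
\begin{enumerate}[({A}1)]
\item $E(x,\lambda)$, $\Im\lambda>0$, is an invertible matrix solution with $E(0)=I$. The functions $\cM_x$ defined by \eqref{eq:W} are Herglotz, and \eqref{eq:sym} holds.
\item $g(x,k)$ is analytic in a neighbourhood of $\overline\Pi\setminus\{0\}$ and real for $k>0$. For $0<\arg k\le\pi/4$ we have $g(x)=E(x)g(0)\ne0$.
\item The expansions \eqref{eq:exp} hold as $k\to\infty$, uniformly in $x\in[0,t]$: for $X$ in the open first quadrant, and for $w$ in $S_0$.
\end{enumerate}
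Let $2\nu_x$ be the measure of the Herglotz function $\tr\cM_x$; it is even by \eqref{eq:sym}. Let $\mu_x=\frac1{2\pi}\Delta_k\log\abs{g(x,k)}$, which is a positive measure on $\Pi$. Put
\[
\cR_x=\cS(\nu_x)+\int_\Pi h(k^2)\,\dd\mu_x(k)\in[0,\infty].
\]

\begin{proposition}\label{prp:step}
Under {\rm(A1)--(A3)}, we have $\displaystyle\cR_0=\cR_t+\frac18\int_0^t(u^2+2v^2)\dd x$.
\end{proposition}
\begin{proof}
\emph{Step 1: two boundary relations.} Define
\[
\fu(k)=\log\frac{\abs{g(0,k)}}{\abs{g(t,k)}}-t\Re k,\qquad
\fd(k)=-\log\abs{\det E(t,k^2)}-t(\Re k+\Im k).
\]
The function $\fu$ is symmetric about the real axis. It is smooth in $\overline\Pi\setminus\{0\}$, apart from logarithmic singularities at isolated real points. The function $\fd$ is harmonic in the first quadrant and symmetric about the ray $\arg k=\pi/4$.

Solving \eqref{eq:f} from either end of $[0,t]$, we get
\[
\norm{E(t)^{\pm1}}\le C(1+\norm{\cM_0}+\norm{\cM_t})
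\]
for bounded $\lambda$. Herglotz functions are locally in $H^p$ for $p<1$. Hence $\fd$ attains its boundary values on $\bbR_+$ in $L^1_{\rm loc}$. Moreover,
\begin{equation}
\abs\fu+\abs\fd\le C(1+\abs{\log\Im\lambda})\quad\text{for bounded }k\in S_0.
\label{eq:zero}
\end{equation}

For $\lambda\in\ii\bbR_+$, \eqref{eq:sym} says that $E^*=\adj E$, so $E^*E=(\det E)I$. Therefore
\begin{equation}
\fd=2\fu\quad\text{for }\arg k=\pi/4.
\label{eq:bc1}
\end{equation}
For a.e.\ $k>0$ the vector $\cM_xg(x)=Jg'(x)$ is real. So the real symmetric matrix $\Im\cM_x$ annihilates $g(x)$, and
\[
\jap{\Im\cM_x\,\xi,\xi}=2\pi\frac{\dd\nu_x}{\dd\lambda}\frac{\abs{\det\{\xi,g(x)\}}^2}{\abs{g(x)}^2},\qquad\xi\in\bbC^2.
\]
By \eqref{eq:flux}, $\Im\cM_0=E(t)^*(\Im\cM_t)E(t)$, and $g(t)=E(t)g(0)$. Writing $\omega_x=\dd\nu_x/\dd\nu_\fr$, we obtain
\begin{equation}
\omega_t=\ee^{2(\fd-\fu)}\omega_0\quad\text{for a.e.\ }k>0.
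\label{eq:bc2}
\end{equation}

\emph{Step 2: Green's formula.} Let $k=r\ee^{\ii\theta}$, and consider
\[
h=\tfrac23r^3(\cos3\theta+\sin3\abs\theta),\qquad\tilde h=\tfrac23r^3\sin3\theta.
\]
Both are harmonic in $S_0$; $h$ vanishes at $\theta=\pm\pi/4$ and $\tilde h$ at $\theta=0$. Let $0\le\eta\in C_c^\infty(\bbR_+)$ be a function of $r$. Apply Green's formula to $\fu$ and $\eta h$ in $\Pi$, taking into account the jump of $\partial_\theta h$ at $\theta=0$. Apply it also to $\fd$ and $\eta\tilde h$ in $S_0$, where $\partial_\theta\fd=0$ at $\theta=\pi/4$. This gives
\begin{align*}
\pi\int\eta h\,\dd(\mu_0-\mu_t)&=\int_{S_0}\fu\,\Delta(\eta h)\,\dd^2k+\int_0^\infty\eta r^2\bigl(2\fu(r)+2\sqrt2\,\fu(r\ee^{\ii\pi/4})\bigr)\dd r,\\
0&=\int_{S_0}\fd\,\Delta(\eta\tilde h)\,\dd^2k+\int_0^\infty\eta r^2\bigl(2\fd(r)+\sqrt2\,\fd(r\ee^{\ii\pi/4})\bigr)\dd r.
\end{align*}
When we subtract, the terms on the ray $\theta=\pi/4$ cancel by \eqref{eq:bc1}. On the real axis we use \eqref{eq:bc2} and $\dd\nu_\fr=\pi^{-1}r^2\dd r$. Let $\cR_x[\eta]$ denote $\cR_x$ with the weight $\eta(\sqrt{\abs\lambda})$ inserted in every term. Then
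\begin{equation}
\cR_0[\eta]=\cR_t[\eta]+T_1+T_2,
\label{eq:eta}
\end{equation}
where
\begin{gather*}
T_1=\frac1\pi\int_0^\infty r^{-3}(r^7\eta')'\,\Xi(r)\dd r,\qquad
T_2=\frac12\int_\bbR\eta(\sqrt{\abs\lambda})\,\dd(\nu_0-\nu_t),\\
\Xi(r)=\frac23\int_0^{\pi/4}\bigl(\fu\cdot(\cos3\theta+\sin3\theta)-\fd\sin3\theta\bigr)\dd\theta.
\end{gather*}
Let $\chi$ be smooth and non-increasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Take $\eta(r)=\chi(r/\tau)(1-\chi(r/\eps))$ and let $\eps\to0$. By \eqref{eq:zero}, the interval $[\eps,2\eps]$ contributes $O(\eps^3\abs{\log\eps})$ to $T_1$. Point masses at $\lambda=0$ contribute equally to both sides of \eqref{eq:eta}. By monotone convergence, \eqref{eq:eta} therefore holds for $\eta(r)=\chi(r/\tau)$.

\emph{Step 3: the limit $\tau\to\infty$.} Put
\[
c_1=\frac12\int_0^tu,\qquad c_2=\frac{u(t)-u(0)}4,\qquad c_3=\frac18\int_0^t(u^2+2v^2-u'').
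\]
We have $(\log\det E)'=\tr W_x$ and $g_2'/g_2=-k+X_{22}+X_{21}w$. So \eqref{eq:exp} gives
\[
\fu=\Re\Bigl(\frac{c_1}k+\frac{c_2}{k^2}-\frac{c_3}{k^3}\Bigr)+O(r^{-4}),\quad
\fd=\Re\Bigl(\frac{(1+\ii)c_1}k-\frac{(1-\ii)c_3}{k^3}\Bigr)+O(r^{-4}).
\]
In the integral defining $\Xi$, the coefficient of $c_1/r$ is $\cos4\theta$, with integral $0$. The coefficient of $c_2/r^2$ is $\cos2\theta(\cos3\theta+\sin3\theta)$, with integral $3/5$. The coefficient of $c_3/r^3$ is $-1$. Thus
\[
\Xi(r)=\frac{2c_2}{5r^2}-\frac{\pi c_3}{6r^3}+O(r^{-4}),\qquad
T_1=-\frac{2c_2}\pi\int_0^\infty\eta\,\dd r+c_3+O(\tau^{-1}).
\]
Next, by \eqref{eq:exp},
\[
\tr(\cM_0-\cM_t)=-\frac{2(1-\ii)c_2}k-\frac{u'(t)-u'(0)}{2k^2}+O(k^{-3}).
\]
Stieltjes inversion, with the contour moved to the semicircle $\abs\lambda=r^2$, gives
\[
\frac12(\nu_0-\nu_t)([-r^2,r^2])=\frac{2c_2}\pi r+\frac{u'(t)-u'(0)}8+O(r^{-1}).
\]
Integrating against $-\eta'(r)\dd r$, we find
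\[
T_2=\frac{2c_2}\pi\int_0^\infty\eta\,\dd r+\frac{u'(t)-u'(0)}8+O(\tau^{-1}).
\]
Hence $T_1+T_2\to\frac18\int_0^t(u^2+2v^2)$, while $\cR_x[\eta]$ increases to $\cR_x$.
\end{proof}

To relate $\mu_0$ to $\cE$, put
\begin{equation}
\Psi(k^2)=\frac{g_2(0,k)-\ii g_1(0,k)}{g_2(0,k)+\ii g_1(0,k)}.
\label{eq:Psi}
\end{equation}
We have $2\abs g^2=\abs{g_2-\ii g_1}^2+\abs{g_2+\ii g_1}^2$ and, away from poles, $\Delta\log(1+\abs\Psi^2)=4\mathsf s_\Psi^2$. Therefore
\begin{equation}
\int_\Pi h(k^2)\dd\mu_0=\frac23\sum_jk_j^3+\frac1\pi\int_{\Re\lambda>0}h\,\mathsf s_\Psi^2\,\dd^2\lambda,
\label{eq:mu}
\end{equation}
where $k_j>0$ are the zeros of $g(0,\cdot)$, counted with multiplicity.

\subsection{The direct inequality}
\begin{proposition}\label{prp:direct}
If $q\in L^2$, then its spectral pair is admissible and $\cR(\nu,\psi)\le\cI(q)$.
\end{proposition}
\begin{proof}
First let $q\in C_c^\infty(0,t)$. Let $E$ be the Weyl solution and $g$ the Jost solution. Then (A1) and (A2) are clear. To check (A3), subtract from $X$ and $w$ their formal series up to $k^{-4}$ and $k^{-3}$ respectively. The remainders vanish at $x=t$, and by \eqref{eq:X}, \eqref{eq:w} they solve equations with inhomogeneous terms $O(k^{-4})$ and $O(k^{-3})$. The linear terms of size $k$ generate contractions in the direction of decreasing $x$, because $\Re K\ge0$ in the first quadrant and $\Re((1+\ii)k)\ge0$ in $S_0$. So (A3) follows from Gronwall's inequality. Since $\cR_t=0$, Proposition~\ref{prp:step} gives $\cR_0=\cI(q)$.

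Now let $q\in L^2$, and choose $q_n\in C_c^\infty(\bbR_+)$ with $q_n\to q$ in $L^2$. By Lemma~\ref{lma:cont}, the measures $\nu$ converge vaguely. The entropy is lower semicontinuous under vague convergence, by the usual variational formula (cf.\ \cite{KS1})
\[
2\cS(\nu)=\sup\Bigl\{\int\varphi\,\dd\nu+\int\log(1-\varphi)\dd\nu_\fr:\ \varphi\in C_c(\bbR),\ \varphi<1\Bigr\}.
\]
By Section~\ref{sec:4.3}, the functions $g(0,\cdot)$ converge locally uniformly in $\Pi$. Hence $\log\abs{g(0,\cdot)}$ converge in $L^1_{\rm loc}$, and the measures $\mu_0$ converge vaguely. Since $h$ is positive and continuous, we conclude that
\[
\cS(\nu)+\int_\Pi h(k^2)\dd\mu_0\le\cI(q).
\]
Define $\Psi$ by \eqref{eq:Psi}. It is unimodular on $\bbR_+$. For large $k>0$, Lemma~\ref{lma:ric} applies with $x_0=0$ and gives $z(0)\to0$, so $\Psi(+\infty)=1$. By Theorem~\ref{thm:psi}, $\psi=\Psi$ holds $\nu$-a.e.\ on $\bbR_+\setminus\{k_j^2\}$. Thus $Z\subset\{k_j^2\}$, and \eqref{eq:mu} completes the proof.
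\end{proof}

\section{The inverse problem}\label{sec:7}

Call an admissible pair \emph{attained} if it is the spectral pair of some $q\in L^2$ with $\cI(q)\le\cR(\nu,\psi)$. We will show that all admissible pairs are attained.

\subsection{Regular pairs}
Call a pair \emph{regular} if the following two conditions hold.
\begin{itemize}
\item $\dd\nu=\omega\,\dd\nu_\fr$, where $\omega>0$ and $\omega-1\in C_c^\infty(\bbR\setminus\{0\})$.
\item $\psi=\Psi$ on $\bbR_+$, where $\Psi$ is rational, $\abs\Psi=1$ on $\bbR$ and $\Psi(\infty)=1$.
\end{itemize}
Then $\Psi=P/P^\sharp$ for a monic polynomial $P$ coprime to $P^\sharp$. Regular pairs are admissible, since $\mathsf s_\Psi=O(\abs\lambda^{-2})$.

\begin{proposition}\label{prp:reg}
Every regular pair is attained.
\end{proposition}
\begin{proof}
\emph{Step 1: the initial data.} Define $\widetilde\Sigma$ by \eqref{eq:Sigmat}, and put
\[
\cM_0(\lambda)=\cM_\fr(\lambda)+\int_\bbR\frac{\dd(\widetilde\Sigma-\widetilde\Sigma_\fr)(s)}{s-\lambda},\qquad W_0=J\cM_0,\qquad X(0)=W_0+K.
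\]
The density of $\widetilde\Sigma-\widetilde\Sigma_\fr$ is H\"older continuous. For large $\pm s>0$ it equals $\pm\abs s^{1/2}G(\abs s)$, where $G$ is rational and $G(\infty)=0$. So $\cM_0$ is a Herglotz function with measure $\widetilde\Sigma$, continuous in $\Im\lambda\ge0$. By residues, for large $s_0$,
\[
\int_{s_0}^\infty\frac{\sqrt s\,G(s)}{s-\lambda}\dd s-\pi\ii kG(\lambda)
\]
is analytic at $\lambda=\infty$ and vanishes there. The negative half-axis is treated in the same way. Hence $X(0)$ extends from the first quadrant to a function of $k$ that is analytic at $\infty$ and vanishes there. By \eqref{eq:Sigmat} and the parity of $\nu$ and $\psi$, it satisfies
\begin{equation}
X=JX^TJ,\qquad X(k)=\Omega^{-1}\,\overline{X(\ii\overline k)}\,\Omega.
\label{eq:Xsym}
\end{equation}

\emph{Step 2: the Riccati flow.} Let $\cA_\tau$ be the Banach algebra of matrix functions that are continuous in $\abs k\ge\tau$, analytic in $\abs k>\tau$ and tend to $0$ at infinity. Then $X(0)\in\cA_{\tau_0}$ for some $\tau_0>1$. Consider \eqref{eq:X} with $V$ now \emph{defined} by
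\[
V=-\lim_{k\to\infty}(KX+XK).
\]
This is an autonomous differential equation in $\cA_\tau$ whose right-hand side is a continuous quadratic polynomial. It has a unique local solution, smooth in $x$, and the existence time depends only on $\tau$ and the norm of the initial value. Let $T\le\infty$ be the supremum of those $t$ for which the solution exists on $[0,t]$ in some $\cA_\tau$. In Steps 2--4 we work on such an interval $[0,t]$, and we put $W=X-K$.

By uniqueness, \eqref{eq:Xsym} persists. Consequently, $V_{21}=-V_{12}$ is real and $V_{11}=\overline{V_{22}}$. We claim that $V_{22}$ is real. Let $D=W-W^\sharp=\diag(2\ii k,0)+X-X^\sharp$. Then $D'=V-\overline V-WD-DW^\sharp$, and so
\[
(\det D)'=\tr\bigl((V-\overline V)\adj D\bigr)-\tr(W+W^\sharp)\det D.
\]
The function $\det D$ is analytic at $k=\infty$, with value $2\Im V_{22}$. By the maximum principle, $\norm{V-\overline V}\le\max_{\abs k=\tau}\abs{\det D}$. At $x=0$ we have $\det D=0$, because $D=2\ii J\Im\cM_0$ has rank one for large $k>0$. Gronwall's inequality on the circle $\abs k=\tau$ gives $\det D\equiv0$, and the claim follows. Thus $V$ has the form required in \eqref{eq:f}, with a smooth potential $q=u+\ii v$ on $[0,T)$.

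\emph{Step 3: the Herglotz property.} For $\Im\lambda\ge0$, let $E$ solve \eqref{eq:f} with $E(0)=I$ and $E'(0)=W_0$. For $\abs k\ge\tau$ we have $E'=WE$. Put $N_\pm=JE'\pm\ii E$. By \eqref{eq:flux},
\begin{equation}
\frac14(N_+^*N_+-N_-^*N_-)=\Im(E^*JE')=\Im\cM_0-\Im\lambda\int_0^xE^*E.
\label{eq:N}
\end{equation}
For real $\lambda$ this is non-negative. Since $N_+$ and $N_-$ have no common null vector, $N_+$ is then invertible and $\norm{N_-N_+^{-1}}\le1$. For large $\abs\lambda$, uniformly in $x\le t$, the matrix $N_+=(JW+\ii)E$ is invertible and $N_-N_+^{-1}\to I$. At $x=0$, $N_+$ is invertible in the whole closed half-plane. By the argument principle, this remains true for all $x\le t$. The maximum principle now gives $\norm{N_-N_+^{-1}}\le1$ for $\Im\lambda\ge0$.

Hence \eqref{eq:N} is non-negative for all $x<T$. For $\Im\lambda>0$ it is strictly decreasing in $x$, and therefore positive definite. So $E$ is invertible and $\cM_x$ is Herglotz. The symmetries \eqref{eq:sym} are inherited from $x=0$. This proves (A1).

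\emph{Step 4: the solution $g$.} Define the real rational vector function $\gamma$ by
\[
\gamma_2-\ii\gamma_1=\frac{P(\lambda)}{(\lambda+1)^{\deg P}},\qquad\gamma_2+\ii\gamma_1=\frac{P^\sharp(\lambda)}{(\lambda+1)^{\deg P}}.
\]
It has no zeros, and $\gamma(\infty)=(0,1)^T$. By \eqref{eq:Sigmat}, $(\Im\cM_0)\gamma=0$ on $\bbR_+$. So $W_0\gamma$ is real there and extends by reflection to $\Re k>0$. The solution $g$ with $g(0)=\gamma$ and $g'(0)=W_0\gamma$ therefore satisfies (A2) and \eqref{eq:Psi}.

This solution also extends analytically to $\tau_0<\abs k<\infty$, and $g'=Wg$ for $\abs k\ge\tau$. Since $g$ is real for $k>0$, we have $Dg=0$. Thus $w=-D_{12}/D_{11}$ is analytic at $k=\infty$ and is $O(k^{-2})$. The Taylor series of $X$ and $w$ at infinity solve \eqref{eq:X} and \eqref{eq:w}, which gives (A3). By Proposition~\ref{prp:step} and \eqref{eq:mu},
\begin{equation}
\frac18\int_0^T(u^2+2v^2)\dd x\le\cR_0=\cR(\nu,\psi).
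\label{eq:apriori}
\end{equation}

\emph{Step 5: global existence.} Suppose that $T<\infty$, and let $y=\ee^{kx}g$. The equation $y_2'=(X_{22}+X_{21}w)y_2$ and the relation $y_1=wy_2$ show that, for each $x<T$, both $y$ and $y'$ are analytic at $k=\infty$, with values $(0,1)^T$ and $0$. By \eqref{eq:apriori}, $q\in L^1(0,T)$. So $y$ and $y'$ are bounded on the fixed circle $\abs k=\tau_0$, uniformly in $x<T$. By Schwarz's lemma, the matrix
\[
\mathcal Y(x,k)=\bigl\{\Omega^{-1}\overline{y(x,\ii\overline k)},\ y(x,k)\bigr\}
\]
satisfies $\norm{\mathcal Y-I}+\norm{\mathcal Y'}\le C/\abs k$ for all $x<T$ and $\abs k\ge\tau_0$. By \eqref{eq:Xsym}, both columns of $\mathcal Y\ee^{-Kx}$ solve $f'=Wf$. Hence
\[
X=K+(\mathcal Y'-\mathcal YK)\mathcal Y^{-1}.
\]
The right-hand side is analytic for $\abs k\ge\tau_1:=2\max(\tau_0,C)$, and it is bounded on $\abs k=\tau_1$ uniformly in $x<T$. So the $X(x)$, $x<T$, form a bounded subset of $\cA_{\tau_1}$. Restarting the flow close to $T$, we continue it beyond $T$, which is a contradiction.

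Thus $T=\infty$, and $\cI(q)\le\cR(\nu,\psi)$ by \eqref{eq:apriori}. Since \eqref{eq:N} is non-negative for all $x$, $E$ is square-integrable for $\Im\lambda>0$. So it is the Weyl solution, and $(\nu,\psi)$ is the spectral pair of $q$.
\end{proof}

\subsection{Approximation by regular pairs}
We need Dufresnoy's inequality \cite[Chap.~6]{Ha}: if $\Psi$ is meromorphic in the disc $\abs{z-z_0}<r$, and $a=\pi^{-1}\int\mathsf s_\Psi^2\,\dd^2z<1$ with the integral taken over this disc, then
\begin{equation}
\mathsf s_\Psi(z_0)^2\le\frac a{r^2(1-a)}.
\label{eq:duf}
\end{equation}

\begin{proposition}\label{prp:inverse}
Every admissible pair is attained.
\end{proposition}
\begin{proof}
Say that admissible pairs $(\nu_n,\psi_n)$ \emph{approximate} $(\nu,\psi)$ if the measures \eqref{eq:Sigma} converge vaguely and $\limsup\cR(\nu_n,\psi_n)\le\cR(\nu,\psi)$. If the approximating pairs are attained, so is $(\nu,\psi)$. Indeed, their potentials have a subsequence converging weakly in $L^2$, and we can use Lemma~\ref{lma:cont} and the weak lower semicontinuity of $\cI$. In four steps we reduce the claim to Proposition~\ref{prp:reg}. Each modification is made on $\bbR_+$ and extended by parity.

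\emph{Step 1: reduction to finite $Z$ and to $\nu-\nu_\fr$ compactly supported in $\bbR\setminus\{0\}$.} On $\bbR_+\setminus[1/n,n]$, replace $(\nu,\psi)$ by $(\nu_\fr,\Psi)$. Split the mass $\nu(\{0\})$ equally between the points $\pm1/(2n)$. This does not increase $\cR$. The measures $\Sigma$ converge vaguely; near $0$ this uses the oddness of $\psi$.

\emph{Step 2: reduction to rational $\Psi$.} We keep $\nu$ and the values of $\psi$ on $Z$. It suffices to approximate $\Psi$ locally uniformly on $\bbR_+$, with convergence of $\int h\,\mathsf s_\Psi^2$.

The map $m_\eps(\lambda)=(\lambda+\eps)/(1+\eps\lambda)$ takes the right half-plane onto the disc $\cD_\eps$ with diameter $(\eps,1/\eps)$. The functions $\Psi_\eps=\Psi\circ m_\eps/\Psi(1/\eps)$ are unimodular on $\bbR_+$, equal $1$ at infinity, and converge to $\Psi$ as $\eps\to0$. We have
\[
\int_{\Re\lambda>0}h\,\mathsf s_{\Psi_\eps}^2\dd^2\lambda=\int_{\cD_\eps}h\Bigl(\frac{z-\eps}{1-\eps z}\Bigr)\mathsf s_\Psi(z)^2\dd^2z.
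\]
For $z\in\cD_\eps$, the point $\lambda=(z-\eps)/(1-\eps z)$ satisfies
\[
\abs\lambda\le\frac{\abs z}{\abs{1-\eps z}},\qquad\Re\lambda\le\frac{2\Re z}{\abs{1-\eps z}^2}.
\]
Where $\abs{1-\eps z}\ge1/4$, this gives $h(\lambda)\le Ch(z)$, and dominated convergence applies. Over the remaining part of $\cD_\eps$, the integral of $h(\lambda)\dd^2z$ is $O(\eps^{-7/2})$. On the disc $\abs{1-\eps z}<1/2$ we have $h(z)\ge c\eps^{-3/2}$, so the integral of $\mathsf s_\Psi^2$ over that disc is $o(\eps^{3/2})$. By \eqref{eq:duf}, $\mathsf s_\Psi^2=o(\eps^{7/2})$ uniformly on $\abs{1-\eps z}<1/4$. So the remaining part contributes $o(1)$.

Now fix $\eps$. Near $\overline{\cD_\eps}$, write $\Psi=(\gamma_2-\ii\gamma_1)/(\gamma_2+\ii\gamma_1)$, where $\gamma_1,\gamma_2$ are analytic, real on the real axis and have no common zeros. Replace them by their Taylor polynomials at the centre of $\cD_\eps$. The resulting rational functions $\Psi^{(n)}$ converge to $\Psi$ in the spherical metric, uniformly on $\overline{\cD_\eps}$, and their spherical derivatives converge uniformly too. Since $h\circ m_\eps^{-1}$ is integrable on $\cD_\eps$, the rational functions $\Psi^{(n)}\circ m_\eps/\Psi^{(n)}(1/\eps)$ approximate $\Psi_\eps$ as required.

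\emph{Step 3: reduction to $Z=\varnothing$.} Let $\Psi=P/P^\sharp$ and $Z=\{\lambda_1,\dots,\lambda_m\}$. Put
\[
P_\eps=P\prod_j(\lambda-\lambda_j-\ii\eps),\qquad\Psi_\eps=P_\eps/P_\eps^\sharp.
\]
As $\eps\to0$, we have, vaguely in $\bbC$,
\[
\frac1\pi\mathsf s_{\Psi_\eps}^2=\frac1{4\pi}\Delta\log\bigl(\abs{P_\eps}^2+\abs{P_\eps^\sharp}^2\bigr)\longrightarrow\frac1\pi\mathsf s_\Psi^2+\sum_j\delta_{\lambda_j}.
\]
These densities are $O(\abs\lambda^{-4})$ at infinity, uniformly in $\eps$. The weight $h$, extended by zero, is continuous on $\bbC$, and $h(\lambda_j)=\frac23\lambda_j^{3/2}$. Therefore $\pi^{-1}\int h\,\mathsf s_{\Psi_\eps}^2\to\cE(\nu,\psi)$.

Write $\psi(\lambda_j)=(\zeta_j^++\zeta_j^-)/2$ with $\abs{\zeta_j^\pm}=1$. On the interval $\abs{\lambda-\lambda_j}\le\sqrt\eps$, the values of $\Psi_\eps$ come within $o(1)$ of every point of the unit circle. So there are points $\lambda_j^\pm\to\lambda_j$ with $\Psi_\eps(\lambda_j^\pm)\to\zeta_j^\pm$. Move half of the mass $\nu(\{\lambda_j\})$ to each of them, and take $\psi=\Psi_\eps$ on all of $\bbR_+$. The entropy is unchanged. Since $\Psi_\eps\to\Psi$ on $\bbR_+\setminus Z$, the new pairs approximate $(\nu,\psi)$.

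\emph{Step 4: reduction to smooth $\omega$.} On $\bbR_+$, divide $\nu$ by the density $\nu_\fr'$ to obtain a measure $\omega\,\dd\lambda+\dd\beta$ with $\beta$ singular. Let $\varphi_n\ge0$ be an even mollifier and put $\omega_n=1+\varphi_n*(\omega-1)+\varphi_n*\beta$. For large $n$, the pair formed by $\omega_n\dd\nu_\fr$ and $\Psi$ is regular. The function $F(x)=x-1-\log x$ is convex, and $F(x+y)\le F(x)+y$ for $y\ge0$. By Jensen's inequality,
\[
F(\omega_n)\le\varphi_n*F(\omega)+\varphi_n*\beta.
\]
The integral of the right-hand side against $\nu_\fr$ tends to $\cS(\nu)$. So these regular pairs approximate $(\nu,\psi)$.
\end{proof}

\subsection{Uniqueness}
The uniqueness theorems of \cite{PS2,PS3} are stated for bounded and for integrable potentials, so we include a proof for the class that we need.

\begin{lemma}\label{lma:uniq}
Two uniformly locally square-integrable potentials $q$, $\hat q$ with the same Dirichlet spectral pair coincide.
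\end{lemma}
\begin{proof}
Let $k\to\infty$ along $\arg k=\pi/4$. Lemma~\ref{lma:ric} applies with $Y_1=A$, $x_0=0$ and $p_\delta=O(\abs k^{-3/2})$. By \eqref{eq:Y1}, the solutions with $B=zA$ decay exponentially, so they are the Weyl solutions. Hence, uniformly in $x$,
\[
W_x=K(z-I)(I+z)^{-1}=-K+O(\abs k^{-1/2}).
\]
The functions $\cM_0$ and $\hat\cM_0$ have the same measure, and their difference tends to zero along $\ii\bbR_+$. So they coincide.

Let $\Theta$, $\Phi$ solve \eqref{eq:f} with $\Theta(0)=I$, $\Theta'(0)=\Phi(0)=0$ and $\Phi'(0)=J$. Then $E=\Theta+\Phi\cM_0$. For fixed $x$, the function
\[
G=\hat\Phi\Theta^T-\hat\Theta\Phi^T=\hat\Phi E^T-\hat E\Phi^T
\]
is real entire in $\lambda$, of order at most $1/2$. On our ray, $\norm E\le C\ee^{-x\Re k}$ by the estimate for $W_x$, and $\norm\Phi\le C\abs k^{-1}\ee^{x\Re k}$ by \eqref{eq:AB}. The same holds for $\hat E$ and $\hat\Phi$. So $G\to0$ as $\lambda\to\pm\ii\infty$, and $G=0$ by the Phragm\'en--Lindel\"of principle.

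Let $\mathbf T$, $\hat{\mathbf T}$ be the transfer matrices for $(f,f')$, and let $\mathbf P=\hat{\mathbf T}\mathbf T^{-1}$. The constancy of $\cW$ gives $\mathbf P_{12}=GJ=0$ for all $x$. The differential equation for $\mathbf P$ then yields $\mathbf P_{22}-\mathbf P_{11}=\mathbf P_{12}'=0$ and $\mathbf P_{11}'=\mathbf P_{21}=-\mathbf P_{22}'$. Thus $\mathbf P=I$ and $q=\hat q$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sum}}
By Proposition~\ref{prp:direct}, the spectral map sends $L^2$ into the set of admissible pairs. It is onto by Proposition~\ref{prp:inverse} and one-to-one by Lemma~\ref{lma:uniq}. This proves (i).

Let $q$ be uniformly locally square-integrable, with an admissible pair. By Lemma~\ref{lma:uniq}, $q$ is the potential given by Proposition~\ref{prp:inverse}. So $q\in L^2$, which is (iii), and $\cI(q)\le\cR(\nu,\psi)$. Proposition~\ref{prp:direct} gives the opposite inequality, and (ii) follows. \qed

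\end{document}
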